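\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\czm}{\mu_{CZ}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Finite energy foliations for contact type hypersurfaces in rational and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hofer, Wysocki, and Zehnder proved in 2003 that every nondegenerate Reeb flow on the tight 3-sphere has a finite energy foliation. We prove that such foliations exist on all contact type hypersurfaces in rational or ruled symplectic 4-manifolds, for every contact form, degenerate or not, and every compatible almost complex structure. This covers all fillable planar contact manifolds, all closed contact type hypersurfaces in $\R^4$, and the standard 3-torus. An index calculation for branched covers shows that the foliation is generically stable when the short Reeb orbits are hyperbolic. In contrast, every overtwisted contact structure has a nondegenerate contact form with no stable finite energy foliation.
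\end{abstract}

\tableofcontents

\section{Motivation and results}\label{intro}

A finite energy foliation fills a contact 3-manifold, away from some closed Reeb orbits, with planar surfaces that are transverse to the Reeb flow and lift to pseudoholomorphic curves. Hofer, Wysocki, and Zehnder \cite{HWZ03} constructed one for every nondegenerate contact form on the tight 3-sphere. It has remained an open problem to find the analogue of their theorem on other contact manifolds.

Later constructions are mostly of two kinds. Some choose the contact form to suit the foliation, as for planar open books \cite{ACH, Wopen}, overtwisted manifolds \cite{Wot}, and connected sums \cite{FS}. Others start from a given flow but impose index and linking conditions on its orbits, as in \cite{HSW}. The broken books of Colin, Dehornoy, and Rechtman \cite{CDR} exist for all nondegenerate Reeb flows, but their pages need not be planar or pseudoholomorphic. We know of no earlier existence theorem for arbitrary contact forms on $T^3$ or on general lens spaces, or for arbitrary degenerate forms on $S^3$.

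The obstacle is the appearance of multiply covered curves when one stretches a neck; see \cite{Wcomp, CW} for results on such degenerations. In her work on cylindrical contact homology, Nelson \cite{Ne} deals with covers without perturbing them. She controls them by the Riemann-Hurwitz formula and the iteration formula for the Conley-Zehnder index, and obtains regularity from automatic transversality \cite{Wtrans}. We bring this strategy to bear on foliations. The index calculation gives stability when the short orbits are hyperbolic. When there are elliptic orbits, covers can have negative index. We then work with the slope of an end, a ratio of winding to multiplicity which is unchanged by iteration.

\medskip
\noindent\textbf{Organization of the article.}
The remainder of Section \ref{intro} contains definitions, results, and examples. Section \ref{primer} collects background on punctured spheres. The foliations are constructed in Section \ref{crossings}. Section \ref{stability} contains the index calculations and the nonexistence results.

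\subsection{Foliations, stable and otherwise}

Throughout, $(Y,\xi)$ is a closed connected co-oriented contact 3-manifold and $\lambda$ is a contact form for $\xi$, with Reeb vector field $R$. We write $s$ for the first coordinate on $\R\times Y$. An almost complex structure $J$ is \textbf{$\lambda$-compatible} if it is $\R$-invariant, sends $\partial_s$ to $R$, and restricts to a $d\lambda$-compatible complex structure on $\xi$.

A \textbf{finite energy sphere} is the image $C\subset\R\times Y$ of a proper, somewhere injective $J$-holomorphic map of finite Hofer energy, defined on a sphere with finitely many punctures. It is \textbf{trivial} if it is the cylinder $\R\times\gamma$ over a simple closed Reeb orbit. Its translate by $c\in\R$ is written $C+c$.

\begin{definition}\label{fef}
A \textbf{finite energy foliation} for $(\lambda,J)$ is a set of embedded finite energy spheres of uniformly bounded energy, called \textbf{leaves}, with the following properties.
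\begin{enumerate}
\item[(I)] Every point of $\R\times Y$ lies on exactly one leaf, and translates of leaves are leaves.
\item[(II)] The union $K\subset Y$ of the projections of the trivial leaves, called the \textbf{binding}, is closed. The other leaves project to smooth surfaces transverse to $R$, and these form a continuous foliation of $Y\setminus K$.
\end{enumerate}
\end{definition}

When $\lambda$ is nondegenerate, an end of a curve is \textbf{even} or \textbf{odd} according to the parity of the Conley-Zehnder index of its asymptotic orbit.

\begin{definition}\label{stable}
A finite energy foliation for a nondegenerate contact form is \textbf{stable} if every nontrivial leaf has either Fredholm index 2 and no even end, or Fredholm index 1 and exactly one even end.
\end{definition}

The foliations of \cite{HWZ03} are stable in this sense. The terminology is explained by Remark \ref{automatic}.

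\subsection{Summary of main results}

Following McDuff \cite{Mc}, a closed connected symplectic 4-manifold is \textbf{rational or ruled} exactly when it contains a symplectically embedded sphere of nonnegative self-intersection. We say that $(Y,\xi)$ is \textbf{of ruled type} if it is contactomorphic to a separating contact type hypersurface in such a manifold. Separation is in fact automatic \cite{ABW}.

\begin{theorem}[Existence]\label{main}
Let $(Y,\xi)$ be of ruled type. For every contact form $\lambda$ for $\xi$ and every $\lambda$-compatible $J$ there is a finite energy foliation. Its energy is bounded by a constant $E$ which can be chosen to serve for all $J$ and for all contact forms for $\xi$ that are $C^0$-close to $\lambda$.

If $\lambda$ is nondegenerate, then the binding is a finite link and the leaves form a continuous foliation of all of $\R\times Y$.
\end{theorem}

\begin{theorem}[Stability]\label{mainstable}
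In the situation of Theorem \ref{main}, suppose that $\lambda$ is nondegenerate and that its closed orbits of action at most $E$ are hyperbolic. Then for generic $J$ there is a stable finite energy foliation.
\end{theorem}

Colin, Ghiggini, and Honda showed that all orbits below a given action can be made hyperbolic by a $C^1$-small rescaling of the contact form; see \cite[\S 2]{BH}. Theorem \ref{mainstable} therefore applies to a $C^1$-dense set of contact forms.

Wendl \cite{Wot} constructed finite energy foliations on every overtwisted contact manifold, for a specially chosen contact form. One might hope to deform these to stable foliations for all nondegenerate forms, as is done on $S^3$ in \cite{HWZ03}. This is impossible.

\begin{theorem}[Nonexistence]\label{ot}
Every closed overtwisted contact 3-manifold has a nondegenerate contact form which admits no stable finite energy foliation, for any $J$.
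\end{theorem}

\begin{example}[Planar manifolds]
A weakly fillable planar contact manifold is strongly fillable \cite{NW}, and a strong filling embeds in a closed symplectic manifold containing a symplectic sphere of square zero \cite{Et}. Such manifolds are therefore of ruled type. They include all tight lens spaces \cite{Sc} and their connected sums.
\end{example}

\begin{example}[Energy surfaces]
Every closed connected contact type hypersurface in $\R^4$ is of ruled type, as it lies in a large $\mathbb{CP}^2$. In the planar circular restricted three-body problem, the regularized bounded energy surfaces below and slightly above the first critical value are tight contact manifolds $\mathbb{RP}^3$ and $\mathbb{RP}^3\#\mathbb{RP}^3$ \cite{AFKP}. By the previous example they have finite energy foliations, for every mass ratio.
\end{example}

\begin{example}[Cotangent bundles]\label{cotangent}
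The sphere, the torus, and all closed nonorientable surfaces occur as real loci of rational surfaces, and hence as Lagrangians in them. Their unit cotangent bundles are thus of ruled type. On the other hand, the geodesic flow of a closed orientable hyperbolic surface has no finite energy foliation, by Proposition \ref{anosov}. So \emph{every contact form for the standard structure on the unit cotangent bundle of a closed surface has a finite energy foliation if and only if the surface is $S^2$, $T^2$, or nonorientable.}
\end{example}

\begin{remark}[Limitations]
We do not prove stability in the presence of short elliptic orbits, so for nondegenerate forms on $S^3$ the theorem of \cite{HWZ03} remains more precise. We assert continuity, not smoothness, in the directions transverse to the leaves. Theorem \ref{ot} does not exclude foliations that are not stable.
\end{remark}

\subsection{Nuisances of the nodal}

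Stretching a ruled surface along $Y$ produces a finite energy sphere through every point of $\R\times Y$. These spheres need not form a foliation, for two reasons.

First, limits of disjoint curves can cross at nodes. For fixed $\varepsilon\neq0$ the curves $(x-ty)y=\varepsilon$ in $\mathbb{C}^2$ are pairwise disjoint as $t$ varies, but their limits as $\varepsilon\to0$ contain the lines $x=ty$. Covers of negative index prevent us from excluding such nodes by a dimension count.

Second, the limit family need not be $\R$-invariant. One can translate it to infinity and take a further limit, but this may create new nodes.

We therefore allow each curve a bounded number of exceptional points, and choose a family of such curves which minimizes a complexity. Minimality yields curves that move off to infinity without degenerating, and a counting argument makes some widely separated pairs among them disjoint. This determines the slopes of their ends. It then follows that \emph{all} translates of the limit curves are disjoint or equal.

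\section{A primer on punctured spheres}\label{primer}

\subsection{Energy and compactness}

Let $C$ be a proper $J$-holomorphic curve in $I\times Y$, where $I$ is an interval. The integral of $\lambda$ over a regular slice $C\cap(\{s\}\times Y)$ is nonnegative, and by Stokes' theorem it is nondecreasing in $s$. Its supremum is the \textbf{energy} of $C$, which agrees with the Hofer energy. The \textbf{area} $A(C)=\int_C d\lambda$ is at most the energy. A finite energy sphere has zero area exactly when it is trivial.

Two curves, possibly equal, \textbf{cross} at $x$ if a local branch of the first and a different local branch of the second both pass through $x$. By positivity of intersections, crossings are isolated and persist under small perturbations of the branches.

\begin{lemma}[Compactness]\label{compact}
Let $(\lambda_k,J_k)\to(\lambda,J)$ in $C^\infty$. Let $C_k$ be $J_k$-holomorphic curves of energy at most $E$ which are either finite energy spheres, or the portions of closed embedded spheres lying in necks $[-n_k,n_k]\times Y$ with $n_k\to\infty$.

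Then a subsequence converges, in the local Hausdorff topology, to a finite union of finite energy spheres of energy at most $E$, which we call its \textbf{limit spheres}. Each limit sphere $C$ has an \textbf{exceptional set} $N\subset C$ of at most $\nu_0=\nu_0(\lambda,E)$ points, such that every local branch of $C$ at a point outside $N$ is parametrized by a nonconstant $C^\infty$-limit of holomorphic discs in $C_k$.
\end{lemma}

\begin{proof}
The Riemannian area of $C_k$ in a slab $[a,a+1]\times Y$ is at most $2E$. Target-local Gromov compactness \cite{Fi, FH}, which requires only local bounds on area and genus, gives a proper stable nodal limit. It has genus zero, its dual graph has no cycles, and the convergence is smooth away from the nodes.

A nonconstant component has finitely many ends, by the area bound and the monotonicity lemma. These ends are conformally punctured discs, because $s$ is proper and has Dirichlet integral at most $E$ on each slab. The component therefore covers a finite energy sphere. It has a positive end, which contributes to the total energy at least the minimal period $T_0$ of $R$; see \cite{Ho}. So there are at most $E/T_0$ nonconstant components. By stability and the absence of cycles, each carries fewer than $E/T_0$ nodes. For each limit sphere choose one component covering it, and let $N$ be the image of its nodes.
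\end{proof}

We will repeatedly use the following consequence.
\begin{enumerate}
\item[(P)] If limit spheres of $C_k$ and $C_k'$ cross at a point $x$ lying in neither exceptional set, then for large $k$ the curves $C_k$ and $C_k'$ cross at points converging to $x$.
\end{enumerate}
When $(\lambda,J)$ is fixed and $\lambda$ is nondegenerate, a further subsequence converges to a holomorphic building \cite{BEHWZ}. Each nontrivial limit sphere is then covered by a component of this building.

\subsection{Slopes and linking}\label{asymptotics}

In this subsection $\lambda$ is nondegenerate. Fix a trivialization $\tau$ of $\xi$ along each simple orbit $\gamma$ and a corresponding tubular neighborhood $\R/\Z\times D^2$. If $\theta$ is the rotation number of $\gamma$, then
\begin{equation}\label{cz}
\czm(\gamma^m)=\lfloor m\theta\rfloor+\lceil m\theta\rceil .
\end{equation}
Here $\theta$ is irrational if $\gamma$ is elliptic, and $2\theta\in\Z$ if $\gamma$ is hyperbolic. We need the following facts from \cite{HWZ1, HWZ2, Si08}.

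\begin{enumerate}
\item[(A1)] An end of a nontrivial sphere asymptotic to $\gamma^m$ meets $\{s\}\times Y$, for large $|s|$, in a braid
\[
t\longmapsto\bigl(t,\;e^{\mu s}(f(t)+o(1))\bigr),\qquad t\in\R/m\Z .
\]
Here $f$ is a nowhere vanishing eigenfunction of the suitably normalized asymptotic operator, with eigenvalue $\mu$. We have $\mu<0$ at a positive end and $\mu>0$ at a negative end. We call $e^{\mu s}f$ the \textbf{leading term}. If $f$ has winding number $w$, we call $\sigma=w/m$ the \textbf{slope}.

\item[(A2)] Lifting an eigenfunction to an iterate preserves its eigenvalue and slope. The winding number is a nondecreasing function of the eigenvalue. We have $\sigma\leq\theta$ if $\mu<0$, and $\sigma\geq\theta$ if $\mu>0$. If $m\theta\in\Z$, then exactly one negative and one positive eigenvalue have slope $\theta$, and both are simple.

\item[(A3)] Two distinct ends of the same sign at $\gamma$, lifted to a common iterate, differ by an expression $e^{\mu s}(f(t)+o(1))$ of the same kind.
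\end{enumerate}
Thus of two positive ends at $\gamma$ with different slopes, the one with larger slope decays more slowly. Of two such negative ends, the one with smaller slope decays more slowly.

Disjoint braids in the tube have a linking number $\lk$. If a braid of multiplicity $m$ and slope $\sigma$ lies outside a thinner tube containing a braid of multiplicity $m'$, then
\begin{equation}\label{outer}
\lk=mm'\sigma .
\end{equation}
The intersection number of two surfaces in $[a,b]\times\R/\Z\times D^2$ with disjoint boundaries is the linking number at height $b$ minus that at height $a$. For distinct finite energy spheres we have \cite{Hu, Si11}
\begin{equation}\label{intersection}
C\cdot C'=Q_\tau(C,C')+\sum\nolimits_+\lk-\sum\nolimits_-\lk .
\end{equation}
The term $Q_\tau$ depends only on relative homology classes. The sums contain the asymptotic linking numbers of pairs of positive, respectively negative, ends of $C$ and $C'$ at a common simple orbit.

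Let $u$ parametrize a nontrivial sphere $C$, and let $\pi$ be the projection to $\xi$. The zeros of $\pi\circ du$ are isolated and have positive order. By \cite{HWZ2} their number is
\begin{equation}\label{windpi}
\#(\pi\circ du)^{-1}(0)=c_\tau(C)-\chi(C)+\sum\pm w .
\end{equation}
Here $c_\tau$ is the relative first Chern number of $\xi$, $\chi$ is the Euler characteristic of the punctured domain, and the sum runs over the ends with their signs. Finally, the Fredholm index is
\begin{equation}\label{index}
\ind(C)=-\chi(C)+2c_\tau(C)+\sum\pm\czm(\gamma^m).
\end{equation}

\subsection{Compatible spheres}

\begin{definition}
Finite energy spheres $C$ and $C'$ are \textbf{compatible} if, for every $c\in\R$, the spheres $C$ and $C'+c$ are equal or disjoint. A family is compatible if any two of its members, distinct or not, are compatible.
\end{definition}

The first lemma does not require nondegeneracy.

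\begin{lemma}\label{embedded}
A nontrivial sphere $C$ that is compatible with itself is embedded. Its projection to $Y$ is an injective immersion transverse to $R$.
\end{lemma}

\begin{proof}
Since $0<A(C)<\infty$, we have $C\neq C+c$ for $c\neq0$. So $C$ is disjoint from all these translates. A double point of $C$ would give an intersection with small translates, and so would a zero of $\pi\circ du$, by the local argument in \cite{HWZ2}. Hence neither occurs.
\end{proof}

The second is part of Siefring's criterion for disjointness of projections \cite{Si11}. We include a proof.

\begin{lemma}\label{criterion}
Let $\lambda$ be nondegenerate and let $C,C'$ be nontrivial spheres, possibly equal. Suppose that each is disjoint from the cylinders over the asymptotic orbits of the other. Suppose also that any two ends of $C$ and $C'$ at a common simple orbit have the same slope. Then $C$ and $C'$ are compatible.
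\end{lemma}

\begin{proof}
Call $c$ \textbf{regular} if no end of $C$ and end of $C'+c$ have lifts to a common iterate with the same leading term. Translation multiplies a leading term by $e^{-\mu c}$, so all but finitely many $c$ are regular.

Let $c$ be regular, and consider two ends of the same sign with common slope $\sigma$. The leading term of the difference of two lifts is either one of their leading terms, up to sign, or a nonzero difference of two eigenfunctions with the same eigenvalue. In both cases it has slope $\sigma$. So the asymptotic linking number is $mm'\sigma$. By (\ref{intersection}), $C\cdot(C'+c)$ is the same for all regular $c$.

We evaluate it for $c\ll0$. Fix $r$ so large that, outside $[-r,r]\times Y$, both $C$ and $C'$ consist of ends as in (A1). Over $[-r,r]$ and over $[c-r,c+r]$, one of the curves $C$ and $C'+c$ is close to cylinders which the other misses. So there are no intersections there. At each of the four heights $\pm r$ and $c\pm r$, every pair of braids in a common tube has linking number $mm'\sigma$ by (\ref{outer}), as it does at $\pm\infty$. The three remaining ranges of heights therefore contribute zero.

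Thus $C\cap(C'+c)=\emptyset$ for all regular $c$. Since crossings persist, there is no crossing for any $c$.
\end{proof}

\section{Circumventing crossings}\label{crossings}

\subsection{Arrays of spheres}

\begin{proposition}\label{neck}
Let $(Y,\xi)$ be of ruled type and let $\lambda_0$ be a contact form for $\xi$. There is a constant $E$ with the following property. Let $\lambda=e^g\lambda_0$ with $|g|<1$, let $J$ be $\lambda$-compatible, and let $n\geq1$. Then $([-n,n]\times Y,J)$ embeds in a closed almost complex manifold in which pairwise disjoint embedded holomorphic spheres cover a dense set. The portions of these spheres in the neck have energy at most $E$.
\end{proposition}

\begin{proof}
After blowing up away from $Y$, the ambient manifold $(M,\omega)$ contains a symplectic sphere whose class $F$ has $F\cdot F=0$ and $c_1(F)=2$. The Gromov-Witten count of spheres in class $F$ through a point is 1, by automatic transversality and positivity of intersections \cite{Mc, Wbook}.

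Write $M=M_-\cup_YM_+$, with the Liouville vector field pointing out of $M_-$, and let $\alpha$ be the induced contact form. For $T\geq0$ the manifolds
\[
(M_-,e^{-T}\omega)\ \cup\ ([-T,0]\times Y,\,d(e^s\alpha))\ \cup\ (M_+,\omega)
\]
form a symplectic deformation, so the count is unchanged. Taking $T$ large and rescaling, we may assume that $M$ contains $([-3,3]\times Y,d(e^s\lambda_0))$. It then contains the collar $([-2,2]\times Y,d(e^s\lambda))$. Put $E=\omega(F)$.

Define $J_n$ on the collar by pulling back $J$ under a reparametrization of $s$. Choose the reparametrization to be a translation outside $[-1,0]$ and to map $[-1,0]$ onto $[-n,n]$. Then $J_n$ is $\omega$-compatible. Extend it over $M$ independently of $n$. Since $\omega$ is exact on the collar, every nonconstant closed curve leaves it. So for a generic extension, all simple $J_n$-spheres are regular, for all $n$.

Simple spheres then have $c_1\geq1$, and only countably many have $c_1=1$. Through a point on none of these there passes a simple sphere in class $F$. Such spheres are embedded by the adjunction formula, and distinct ones are disjoint.

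Let $\ell(s)$ be the integral of $\lambda$ over the slice of such a sphere at height $s$ in the collar. Then $E\geq e\,\ell(1)-\ell(0)\geq\ell(0)$, which is the energy bound.
\end{proof}

Until Section \ref{limits} we fix such a pair $(\lambda,J)$, with $\lambda$ nondegenerate. Let $P\subset Y$ be the union of the finitely many simple orbits of action at most $E$. Fix points $y_1,\dots,y_q\in Y\setminus P$. All spheres will have energy at most $E$, so those whose projections pass through some $y_i$ are nontrivial.

\begin{definition}
An \textbf{array} is a family of finite energy spheres $C_{i,j}$, for $1\leq i\leq q$ and $j\in\Z$, together with finite sets $N_{i,j}\subset\R\times Y$ of uniformly bounded cardinality, such that:
\begin{enumerate}
\item[(i)] $C_{i,j}$ passes through $(j,y_i)$;
\item[(ii)] every crossing of $C_{i,j}$ and $C_{i',j'}$ lies in $N_{i,j}\cup N_{i',j'}$, also when $(i,j)=(i',j')$.
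\end{enumerate}
\end{definition}

\begin{lemma}\label{arrays}
Arrays exist. Given an array $\{C_{i,j}\}$, there are integers $a_k\to\infty$ and an array $\{C'_{i,j}\}$ such that each $C'_{i,j}$ is a limit sphere of the sequence $C_{i,j+a_k}-a_k$.
\end{lemma}

\begin{proof}
In Proposition \ref{neck} choose spheres through points converging to $(j,y_i)$ as $n\to\infty$. Apply Lemma \ref{compact} to all $(i,j)$ along a diagonal subsequence. Let $C_{i,j}$ be a limit sphere through $(j,y_i)$ and let $N_{i,j}$ be its exceptional set. Then (ii) follows from (P).

For the second claim, argue in the same way with the translates $C_{i,j+a}-a$ as $a\to\infty$. Pass to a further subsequence so that each point of $N_{i,j+a_k}-a_k$ converges or escapes to infinity. Let $N'_{i,j}$ consist of the limits of these points and the new exceptional set. The bound on the cardinalities increases by at most $\nu_0$, and (ii) again follows from (P).
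\end{proof}

\subsection{Complexity}

For a nontrivial sphere $C$, let $p(C)$ be its number of punctures and let $\iota(C)=C\cdot(\R\times P)\geq0$. Its \textbf{complexity} is the triple
\[
\kappa(C)=\bigl(A(C),\,p(C),\,\iota(C)\bigr),
\]
and complexities are ordered lexicographically.

Only finitely many complexities occur. Indeed, there are finitely many possible collections of asymptotic orbits, and by the compactness theorem of \cite{BEHWZ} there are finitely many relative homology classes. Within each class, $\iota$ is bounded above by (\ref{intersection}) and the slope bounds in (A2).

We say that $C_k$ converges \textbf{tamely} to $C$ if it converges, without translation, to the building consisting of the simple curve $C$ alone, and if $\iota(C_k)=\iota(C)$. This has two consequences.

\begin{enumerate}
\item[(T1)] For large $r$, and then for large $k$, the part of $C_k$ outside $[-r,r]\times Y$ consists of annuli which stay in the tubes and are disjoint from $\R\times P$. The ends of $C_k$ have the same multiplicities and slopes as those of $C$.
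\item[(T2)] If $a_k\to\infty$, then $C_k+a_k$ converges in $C^\infty_{\mathrm{loc}}$ to unbranched covers of the cylinders over the negative asymptotic orbits of $C$. Any given point of $\R\times Y$ lies on only finitely many of the curves $C_k+a_k$.
\end{enumerate}

The disjointness in (T1) holds because all $\iota(C)$ intersections of $C_k$ with $\R\times P$ are already found in $[-r,r]\times Y$. The winding number of an end can therefore be read off at height $\pm r$, which gives the claim about slopes. The last claim in (T2) follows from the convergence for points off $\R\times P$, and from (T1) for points on it.

\begin{lemma}\label{drop}
Let $C$ be a nontrivial limit sphere of finite energy spheres $C_k$ of constant complexity $\kappa_0$. Then $\kappa(C)\leq\kappa_0$. If equality holds, a subsequence converges tamely to $C$.
\end{lemma}

\begin{proof}
Pass to a limit building. Area is additive, so $A(C)\leq A(C_k)$. Suppose equality holds. Then one component parametrizes $C$ with degree one, and all others are constant or cover trivial cylinders.

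Let the valence of a component be its number of punctures and nodal points. The dual graph of the building is a tree, so
\[
p(C_k)-2=\sum_{\text{components}}(\text{valence}-2).
\]
Constant components have valence at least 3. A cover of a trivial cylinder has valence at least 2, with equality only if it is unbranched and carries no node. Hence $p(C)\leq p(C_k)$. If equality holds here too, there are no nodes and all other components are unbranched cylinders. By stability the building is then $C$ alone.

In that case the intersections of $C$ with $\R\times P$ persist, so $\iota(C)\leq\iota(C_k)$. Equality is now the definition of tame convergence.
\end{proof}

\subsection{Widely separated spheres}

\begin{lemma}\label{separated}
Let $C_k\to C$ tamely and let $a_k\to\infty$. Let $C'$ be a nontrivial sphere disjoint from every $C_k+a_k$.
\begin{enumerate}
\item[\em(i)] $C$ misses the cylinders over the positive asymptotic orbits of $C'$, and $C'$ misses the cylinders over the negative asymptotic orbits of $C$.
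\item[\em(ii)] Consider ends of $C$ and $C'$ at a common simple orbit, with slopes $\sigma$ and $\sigma'$. If the first is negative and the second positive, then $\sigma'=\sigma$. If they have the same sign, then $\sigma'\leq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curves $C'-a_k$ converge smoothly to covers of the cylinders over the positive orbits of $C'$, and they are disjoint from $C_k$. This gives the first half of (i). The second half follows in the same way from (T2).

For (ii), fix a large $r$ and then a large $k$. The relevant ends of $C_k+a_k$ and $C'$ are disjoint, so their linking number is constant over any range of heights in which both stay in the tube. We compute it by (\ref{outer}). At the heights $\pm r$, the end of $C'$ is the outer one. At the heights $a_k\pm r$, the end of $C_k+a_k$ is the outer one.

\textbf{The end of $C$ is negative and that of $C'$ is positive.} The linking number is $mm'\sigma'$ at height $r$ and $mm'\sigma$ at height $a_k-r$. So $\sigma'=\sigma$.

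\textbf{Both ends are positive.} The linking number is $mm'\sigma$ at height $a_k+r$. If $\sigma'>\sigma$, the end of $C'$ decays more slowly, and the linking number at $+\infty$ is $mm'\sigma'$. This is a contradiction.

\textbf{Both ends are negative.} The linking number is $mm'\sigma'$ at height $-r$. If $\sigma'>\sigma$, the end of $C_k+a_k$ decays more slowly, and the linking number at $-\infty$ is $mm'\sigma$. This is again a contradiction.
\end{proof}

\begin{proposition}\label{finite}
There is a compatible family of finite energy spheres of energy at most $E$ passing through the points $(0,y_1),\dots,(0,y_q)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Tame sequences.} Number the finitely many complexities in increasing order, and so regard $\kappa$ as integer valued. For an array put $\kappa_i=\max_j\kappa(C_{i,j})$. Choose an array which minimizes $\sum_i\kappa_i$, and let $\nu$ bound the cardinalities of its sets $N_{i,j}$.

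Take $a_k$ and $\{C'_{i,j}\}$ from Lemma \ref{arrays}. By Lemma \ref{drop} we have $\kappa_i'\leq\kappa_i$ for all $i$, so minimality gives $\kappa'_i=\kappa_i$. Choose $j(i)$ with $\kappa(C'_{i,j(i)})=\kappa_i$, and put
\[
C^i=C'_{i,j(i)},\qquad U^i_k=C_{i,j(i)+a_k}.
\]
Since $\kappa(U^i_k)\leq\kappa_i$, Lemma \ref{drop} provides a subsequence along which $U^i_k-a_k\to C^i$ tamely, for every $i$.

\textbf{Step 2: Disjoint pairs.} Fix $i$ and $i'$, possibly equal. We claim that there are arbitrarily large $l$ such that $U^i_k\cap U^{i'}_l=\emptyset$ for infinitely many $k$.

By (T2), infinitely many of the curves $U^{i'}_l$ are distinct. Choose $\nu+1$ distinct ones, with $l$ as large as we like, and let $Z$ be the union of the finite sets attached to them in the array. A point outside $Z$ lies on at most one of the chosen curves.

By (T2) again, for large $k$ the curve $U^i_k$ misses $Z$ and differs from the chosen curves. Its intersections with them must then lie in its own finite set, which has at most $\nu$ points. So it misses at least one of the $\nu+1$ curves. The claim follows.

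\textbf{Step 3: Compatibility.} Apply Lemma \ref{separated} with $C=C^i$ and $C'=U^{i'}_l$. For large $l$, the sphere $U^{i'}_l$ has the same asymptotic orbits and slopes as $C^{i'}$, and it meets every cylinder in $\R\times P$ that $C^{i'}$ meets. So the conclusions of that lemma hold for the ordered pair $(C^i,C^{i'})$.

They also hold for $(C^{i'},C^i)$. Together these are the hypotheses of Lemma \ref{criterion}. Hence the spheres $C^i-j(i)$ form the required family.
\end{proof}

\subsection{From finitely many leaves to a foliation}\label{limits}

We now drop the assumption of nondegeneracy.

\begin{lemma}\label{star}
Let $(\lambda_k,J_k)\to(\lambda,J)$, and let $\{C_k,C'_k\}$ be a compatible family of energy at most $E$ for each $k$. Let $C$ and $C'$ be limit spheres of $C_k$ and $C'_k$, with $C$ nontrivial. If $C$ crosses a translate of $C'$ at $x$, then $C'$ is trivial and $x$ lies in the exceptional set of $C$.
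\end{lemma}

\begin{proof}
Let $N$ and $N'$ be the exceptional sets. By Lemma \ref{embedded}, $C_k$ crosses no translate of $C_k'$. So by (P), every crossing of $C$ and $C'+c$ lies in $N\cup(N'+c)$. Moreover, the set of $c$ for which there is a crossing is open.

A nontrivial sphere meets a line $\R\times\{y\}$ in a countable set, because the line lies in the holomorphic surface over the Reeb trajectory of $y$. So $C$ misses $N'+c$ for all but countably many $c$. If $C'$ were nontrivial, then $C'+c$ would likewise miss $N$ for all but countably many $c$, a contradiction. Thus $C'$ is trivial. Then $x$ is a crossing for every $c$, and so $x\in N$.
\end{proof}

\begin{lemma}\label{closure}
Let $\G$ be a translation invariant compatible family for $(\lambda,J)$, of energy at most $E$, whose union is dense. Then the set $\F$ of all limit spheres of sequences in $\G$ is a finite energy foliation.
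\end{lemma}

\begin{proof}
The set $\F$ contains $\G$, covers $\R\times Y$, and is translation invariant. By a diagonal argument it contains the limit spheres of its own sequences. Its nontrivial members form a compatible family by Lemma \ref{star}, so Lemma \ref{embedded} applies to them. Fix a nontrivial $C\in\F$. We make two observations.

(a) \emph{If $\{C,D_k\}$ is a compatible family for each $k$, then no trivial limit sphere of $D_k$ meets $C$.} This is Lemma \ref{star}, since the constant sequence $C$ has empty exceptional set.

(b) \emph{Let $D_k\in\F$ be nontrivial, with points $x_k\in D_k$ converging to $x\in C$. Then for large $k$ a neighborhood of $x_k$ in $D_k$ is a graph over a fixed disc around $x$ in $C$, and these graphs converge to the disc.}

To prove (b), take a small disc $\Delta\subset C$ around $x$ and thicken it to a box $\Delta\times(-\delta,\delta)^2$ using the flows of $\partial_s$ and $R$. By (a) and compatibility, any limit sphere of a subsequence of $D_k$ that meets $C$ is equal to $C$. So for large $k$, the component of $x_k$ in the intersection of $D_k$ with the box stays close to $\Delta\times\{0\}$, and it projects properly to $\Delta$. This projection is a local diffeomorphism by Lemma \ref{embedded}. It is therefore a covering map, and hence a diffeomorphism.

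Now $C$ is a limit sphere of nontrivial members $D_k$ of $\G$. If $C$ met a trivial member of $\G$, then by (b) so would $D_k$ for large $k$, which is impossible. So $C$ is compatible with every member of $\G$. By (a), no trivial member of $\F$ meets $C$. This proves (I) of Definition \ref{fef}.

Limit spheres of trivial spheres are trivial, so the binding is closed. By (b), each point sufficiently near $x$ lies on a graph over $\Delta$ that is contained in a leaf and depends continuously on the point. The projections of these graphs to $Y$ are equal or disjoint, so they give a foliated chart. This proves (II).
\end{proof}

Taking $\G$ to be a finite energy foliation shows that \emph{a finite energy foliation contains all limit spheres of its leaves}.

\begin{proof}[Proof of the existence statement in Theorem \ref{main}]
Take $E$ from Proposition \ref{neck}. Choose $(\lambda_k,J_k)\to(\lambda,J)$, where each $\lambda_k$ is a nondegenerate contact form for $\xi$. Choose a dense sequence $y_1,y_2,\dots$ in $Y$ avoiding the countably many closed orbits of the $\lambda_k$.

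Proposition \ref{finite} gives a compatible family for $(\lambda_k,J_k)$ through $(0,y_1),\dots,(0,y_k)$. Along a diagonal subsequence we obtain, for each $i$, a limit sphere $C_i$ through $(0,y_i)$. The nontrivial $C_i$ form a compatible family by Lemma \ref{star}.

Let $V\subset Y$ be the complement of the closure of $\{y_i: C_i\text{ is nontrivial}\}$. We claim that if $y_i\in V$, then the trivial sphere $C_i$ meets no nontrivial $C_j$. Suppose it did. The projection of $C_j$ is transverse to $R$, so all Reeb trajectories through points near $y_i$ would meet it. The cylinders $C_{i'}$ with $y_{i'}\in V$ would then meet $C_j$ in a dense subset of some open set. But by Lemma \ref{star} all these points lie in the finite exceptional set of $C_j$. This proves the claim.

Let $\G$ consist of the translates of those $C_i$ that are nontrivial or have $y_i\in V$. This family is compatible and its union is dense, so Lemma \ref{closure} applies.
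\end{proof}

\section{Stability, secured and spoiled}\label{stability}

\subsection{Numerics of leaves}

In this subsection $\lambda$ is nondegenerate, $J$ is arbitrary, and $\F$ is any finite energy foliation. The binding is finite, by the energy bound. It contains the asymptotic orbits of all leaves, since $\F$ contains its limit spheres.

Apply Lemma \ref{separated} to constant sequences of leaves, in both orders. This shows that all ends of nontrivial leaves at a simple orbit $\gamma$ have the same slope $\sigma_\gamma$. We call $\gamma$ \textbf{balanced} if $\sigma_\gamma$ equals the rotation number of $\gamma$. We call a nontrivial leaf \textbf{rigid} if it has an end at a balanced orbit.

For a nontrivial leaf $C$, Lemma \ref{embedded} and (\ref{windpi}) give
\begin{equation}\label{euler}
\chi(C)=c_\tau(C)+\sum\pm\, m\,\sigma_\gamma .
\end{equation}
Substituting into (\ref{index}) and using $\chi(C)=2-p(C)$, we obtain
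\begin{equation}\label{leafindex}
\ind(C)=2+\sum_{\text{ends}}(\epsilon-1),\qquad \epsilon=\pm\bigl(\czm(\gamma^m)-2w\bigr).
\end{equation}
The integer $\epsilon$ has the parity of the end. By (\ref{cz}) and (A2) it is nonnegative, and it vanishes exactly when $\gamma$ is balanced.

\begin{lemma}\label{rigid}
There are finitely many rigid leaves up to translation. In particular, the nontrivial leaves that are not rigid have dense union.
\end{lemma}

\begin{proof}
Suppose that three leaves with distinct projections have ends of the same sign at a balanced orbit. Lift these ends to a common iterate. By (A2) their leading terms lie in a single one-dimensional eigenspace. So two of the leaves can be translated to leaves $C\neq C'$ whose lifted ends have the same leading term.

By (A3), the difference of these lifts decays strictly faster. By (A2), its slope is strictly less than $\sigma_\gamma$ if the ends are positive, and strictly greater if they are negative. For all other pairs of lifted ends the corresponding weak inequality holds. By (\ref{intersection}), $C\cdot C'$ is strictly less than $C\cdot(C'+c)$ for regular $c$, in the sense of Lemma \ref{criterion}. But both numbers are zero.
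\end{proof}

The next lemma is a variant of Wendl's compactness theorem \cite{Wcomp}. In our setting it reduces to the Riemann-Hurwitz formula.

\begin{lemma}\label{unbranched}
A limit building of nontrivial leaves $C_k$ has no nodes, and all its components are unbranched covers of leaves.
\end{lemma}

\begin{proof}
Each nonconstant component covers a leaf $D_j$, say with degree $d_j$ and with $b_j$ branch points counted with multiplicity. The right side of (\ref{euler}) is additive over the components of a building, is multiplied by the degree under covers, and vanishes on trivial cylinders. So for large $k$,
\[
\chi(C_k)=\sum_j d_j\,\chi(D_j).
\]
On the other hand, $\chi(C_k)$ is the sum of the Euler characteristics of the components with their nodal points removed. By Riemann-Hurwitz, a nonconstant component with $n_j$ nodal points contributes $d_j\chi(D_j)-b_j-n_j$. A constant component contributes a negative number, by stability. Hence $b_j=n_j=0$ for all $j$, and there are no constant components.
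\end{proof}

Thus leaves through points converging to a trivial cylinder converge to it smoothly, sheet by sheet. This gives foliated charts along the trivial leaves. Observation (b) in the proof of Lemma \ref{closure} gives them along the other leaves. The proof of Theorem \ref{main} is complete.

\subsection{Hyperbolic orbits and branched covers}

\begin{proof}[Proof of Theorem \ref{mainstable}]
For generic $J$, every nontrivial simple curve in $\R\times Y$ has index at least 1; see \cite{Wsft}. In Proposition \ref{neck}, choose the extension of $J$ so that all simple curves in the completions of the two sides of $Y$ also have nonnegative index.

We argue as in \cite[\S 4.2]{Ne}. For a hyperbolic orbit, (\ref{cz}) gives $\czm(\gamma^m)=m\czm(\gamma)$. So if $u$ is a cover of a simple curve $v$ with hyperbolic asymptotic orbits, of degree $d$ and with $b$ branch points, then Riemann-Hurwitz gives
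\begin{equation}\label{cover}
\ind(u)=d\ind(v)+b .
\end{equation}
The index of a building is the sum over its components of the index plus the number of nodal points. Constant components contribute positively, by stability, and the others contribute nonnegatively, by (\ref{cover}). Therefore every limit sphere of a sequence of curves of index at most 2 and energy at most $E$ again has index at most 2.

The closed spheres in class $F$ have index 2. So we may repeat Section \ref{crossings} with $(\lambda_k,J_k)=(\lambda,J)$, minimizing only over arrays of spheres of index at most 2. We obtain a foliation whose leaves all have index at most 2.

If a nontrivial leaf is not rigid, then (\ref{leafindex}) forces $\epsilon=1$ at each end. So it has index 2 and no even end.

Now let $C$ be rigid. By Lemma \ref{rigid}, it is covered by a component $u$ of a limit building of nonrigid leaves, and Lemma \ref{unbranched} applies to this building. An end of $u$ at a balanced orbit cannot continue to an end of the building. It is therefore joined, through trivial cylinders, to a second nontrivial component.

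The total index is 2, so there are exactly two nontrivial components and both have index 1. By (\ref{cover}) both are simple. The building has genus zero, so they are joined along just one end. All other ends of $C$ continue to ends of the building and are odd. Hence $C$ has index 1 and exactly one even end.
\end{proof}

\begin{remark}[Automatic transversality]\label{automatic}
An immersed genus zero curve is Fredholm regular if its index exceeds its number of even ends minus 2 \cite{Wtrans}. So the nontrivial leaves of a stable foliation are regular, whatever $J$ is, and they persist under small changes of $J$.

Moreover, any curve near such a leaf in its moduli space is again a leaf. Indeed, by (\ref{leafindex}) the winding numbers of the leaf are the extreme ones allowed by (A2). Since (\ref{windpi}) is nonnegative, the nearby curve has the same winding numbers. It then misses the binding by (\ref{intersection}), and it is compatible with all leaves by Lemma \ref{criterion}.
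\end{remark}

\subsection{Flows that forbid foliations}

We first complete Example \ref{cotangent}.

\begin{proposition}\label{anosov}
The geodesic flow of a closed orientable hyperbolic surface has no finite energy foliation, for any $J$.
\end{proposition}

\begin{proof}
The stable line bundle is orientable, so it trivializes $\xi$. In this trivialization $c_\tau=0$ and all rotation numbers vanish. By Lemma \ref{rigid}, a foliation would have a nontrivial leaf $C$ that is not rigid. Each end of $C$ has $\pm w\leq-1$, so (\ref{euler}) gives $\chi(C)\leq-p(C)$. But $\chi(C)=2-p(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ot}]
\textbf{Step 1: An invariant block.} Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2$. Replace the origin by its circle of directions, to obtain a one-holed torus $\Sigma$. Near $\partial\Sigma$ use the coordinates $(\rho,\vartheta)$, where $\rho=r^2/2$ and $(r,\vartheta)$ are polar coordinates. In these coordinates $B$ takes the form
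\[
(\rho,\vartheta)\longmapsto\bigl(\rho/g'(\vartheta),\,g(\vartheta)\bigr),
\]
where $g$ is the action of $B$ on directions. So $B$ induces a smooth area-preserving diffeomorphism $\varphi$ of $\Sigma$. All its periodic points, including the four fixed points on $\partial\Sigma$, are hyperbolic with positive eigenvalues.

The map $\varphi^*-1$ is invertible on $H^1(\Sigma;\R)$. Hence the area form has a primitive $\beta$ with $\varphi^*\beta-\beta=dh$, and we may take $h>0$. The form $dt+\beta$ descends to a contact form on
\[
W=(\Sigma\times\R)\big/\bigl((x,t)\sim(\varphi(x),t-h(x))\bigr).
\]
Its Reeb vector field is tangent to $\partial W$. All its closed orbits are positive hyperbolic, so they and their iterates are even. The manifold $W$ is the exterior of the figure-eight knot. Filling it along the slope $\partial\Sigma$ gives the torus bundle $\widehat W$ with monodromy $B$, which has $\pi_2(\widehat W)=0$.

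\textbf{Step 2: The contact form.} Embed $W$ in a ball in $Y$, preserving orientation, and extend its contact form to a neighborhood. Any two co-oriented plane fields on $W$ are homotopic, because $W$ retracts to a 2-complex and $H^2(W;\Z)=0$. So $\xi$ is homotopic to a plane field which agrees near $W$ with the contact structure of Step 1.

By Eliashberg's theorem \cite{El}, this plane field is homotopic relative to $W$ to an overtwisted contact structure, and homotopic overtwisted contact structures are isotopic. After moving $W$ by an isotopy, we therefore have a contact form $\lambda$ for $\xi$ which restricts to $dt+\beta$ on $W$.

The open set $Y\setminus W$ is invariant under the Reeb flow. Multiplying $\lambda$ by a generic positive function equal to 1 on $W$ makes the closed orbits in $Y\setminus W$ nondegenerate. Those in $W$ already are.

\textbf{Step 3: The contradiction.} Suppose that $(\lambda,J)$ has a stable foliation. The binding is finite, so some closed orbit $\gamma$ in the interior of $W$ lies outside it. Leaves of index 1 are rigid by (\ref{leafindex}), so by Lemma \ref{rigid} their projections meet $\gamma$ in a countable set. Hence the projection $S$ of some leaf of index 2 meets $\gamma$.

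All ends of this leaf are odd, so none is asymptotic to an orbit in $W$. Also $S$ is transverse to $\partial W$, because $R$ is tangent to $\partial W$ and transverse to $S$. So a component $S_0$ of $S\cap W$ that meets $\gamma$ is a compact planar surface, properly embedded in $W$.

All intersections of $S_0$ with $\gamma$ are positive. So $[S_0]$ is a nonzero multiple of the generator $[\Sigma]$ of $H_2(W,\partial W)\cong\Z$. It follows that the essential components of $\partial S_0$ are parallel to $\partial\Sigma$. Every component of $\partial S_0$ thus bounds a disc in the solid torus $\widehat W\setminus\operatorname{int}W$. Capping off $S_0$ gives a sphere in $\widehat W$ whose intersection number with $\gamma$ is nonzero. This contradicts $\pi_2(\widehat W)=0$.
\end{proof}

\begin{thebibliography}{BEHWZ}

\bibitem[ACH05]{ACH} C. Abbas, K. Cieliebak, and H. Hofer, The Weinstein conjecture for planar contact structures in dimension three. \emph{Comment. Math. Helv.} \textbf{80} (2005).

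\bibitem[ABW10]{ABW} P. Albers, B. Bramham, and C. Wendl, On nonseparating contact hypersurfaces in symplectic 4-manifolds. \emph{Algebr. Geom. Topol.} \textbf{10} (2010).

\bibitem[AFKP12]{AFKP} P. Albers, U. Frauenfelder, O. van Koert, and G. Paternain, Contact geometry of the restricted three-body problem. \emph{Comm. Pure Appl. Math.} \textbf{65} (2012).

\bibitem[BH18]{BH} E. Bao and K. Honda, Definition of cylindrical contact homology in dimension three. \emph{J. Topol.} \textbf{11} (2018).

\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, and E. Zehnder, Compactness results in symplectic field theory. \emph{Geom. Topol.} \textbf{7} (2003).

\bibitem[CW20]{CW} A. Cioba and C. Wendl, Unknotted Reeb orbits and nicely embedded holomorphic curves. \emph{J. Symplectic Geom.} \textbf{18} (2020).

\bibitem[CDR23]{CDR} V. Colin, P. Dehornoy, and A. Rechtman, On the existence of supporting broken book decompositions for contact forms in dimension 3. \emph{Invent. Math.} \textbf{231} (2023).

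\bibitem[El89]{El} Y. Eliashberg, Classification of overtwisted contact structures on 3-manifolds. \emph{Invent. Math.} \textbf{98} (1989).

\bibitem[Et04]{Et} J. Etnyre, Planar open book decompositions and contact structures. \emph{Int. Math. Res. Not.} (2004).

\bibitem[Fi11]{Fi} J. Fish, Target-local Gromov compactness. \emph{Geom. Topol.} \textbf{15} (2011).

\bibitem[FH20]{FH} J. Fish and H. Hofer, Exhaustive Gromov compactness for pseudoholomorphic curves. \emph{Ast\'erisque} \textbf{415} (2020).

\bibitem[FS18]{FS} J. Fish and R. Siefring, Connected sums and finite energy foliations I: Contact connected sums. \emph{J. Symplectic Geom.} \textbf{16} (2018).

\bibitem[Ho93]{Ho} H. Hofer, Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three. \emph{Invent. Math.} \textbf{114} (1993).

\bibitem[HWZI]{HWZ1} H. Hofer, K. Wysocki, and E. Zehnder, Properties of pseudoholomorphic curves in symplectisations I: Asymptotics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{13} (1996).

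\bibitem[HWZII]{HWZ2} H. Hofer, K. Wysocki, and E. Zehnder, Properties of pseudoholomorphic curves in symplectisations II: Embedding controls and algebraic invariants. \emph{Geom. Funct. Anal.} \textbf{5} (1995).

\bibitem[HWZ03]{HWZ03} H. Hofer, K. Wysocki, and E. Zehnder, Finite energy foliations of tight three-spheres and Hamiltonian dynamics. \emph{Ann. of Math.} \textbf{157} (2003).

\bibitem[HSW23]{HSW} U. Hryniewicz, P. Salom\~ao, and K. Wysocki, Genus zero global surfaces of section for Reeb flows and a result of Birkhoff. \emph{J. Eur. Math. Soc.} \textbf{25} (2023).

\bibitem[Hu14]{Hu} M. Hutchings, Lecture notes on embedded contact homology. \emph{Contact and Symplectic Topology}, Bolyai Soc. Math. Stud. 26, Springer, 2014.

\bibitem[Mc90]{Mc} D. McDuff, The structure of rational and ruled symplectic 4-manifolds. \emph{J. Amer. Math. Soc.} \textbf{3} (1990).

\bibitem[Ne14]{Ne} J. Nelson, Automatic transversality in contact homology I: Regularity. arXiv:1407.3993.

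\bibitem[NW11]{NW} K. Niederkr\"uger and C. Wendl, Weak symplectic fillings and holomorphic curves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{44} (2011).

\bibitem[Sc07]{Sc} S. Sch\"onenberger, Determining symplectic fillings from planar open books. \emph{J. Symplectic Geom.} \textbf{5} (2007).

\bibitem[Si08]{Si08} R. Siefring, Relative asymptotic behavior of pseudoholomorphic half-cylinders. \emph{Comm. Pure Appl. Math.} \textbf{61} (2008).

\bibitem[Si11]{Si11} R. Siefring, Intersection theory of punctured pseudoholomorphic curves. \emph{Geom. Topol.} \textbf{15} (2011).

\bibitem[We08]{Wot} C. Wendl, Finite energy foliations on overtwisted contact manifolds. \emph{Geom. Topol.} \textbf{12} (2008).

\bibitem[We10a]{Wtrans} C. Wendl, Automatic transversality and orbifolds of punctured holomorphic curves in dimension four. \emph{Comment. Math. Helv.} \textbf{85} (2010).

\bibitem[We10b]{Wcomp} C. Wendl, Compactness for embedded pseudoholomorphic curves in 3-manifolds. \emph{J. Eur. Math. Soc.} \textbf{12} (2010).

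\bibitem[We10c]{Wopen} C. Wendl, Open book decompositions and stable Hamiltonian structures. \emph{Expo. Math.} \textbf{28} (2010).

\bibitem[We16]{Wsft} C. Wendl, Lectures on symplectic field theory. arXiv:1612.01009.

\bibitem[We18]{Wbook} C. Wendl, \emph{Holomorphic Curves in Low Dimensions}. Lecture Notes in Math. 2216, Springer, 2018.

\end{thebibliography}
\end{document}
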